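\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\dR}{\mathbf{R}}
\newcommand{\size}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Stab}{Stab}
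\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title[Moduli of semistable objects and ample twists]{Moduli of Bridgeland semistable objects and twists by ample line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety. We prove that if a connected component of its space of numerical stability conditions is preserved by an ample line bundle, then throughout this component the stacks of semistable objects are of finite type and have projective good moduli spaces. The proof rests on an inequality valid for every stability condition: the cohomology of a complex is bounded linearly by the masses of $\dim X+1$ consecutive twists of it. This inequality also gives necessary and sufficient conditions for the mass-Hom bound and for the existence of proper moduli spaces. For 3-folds, we strengthen the theorem of Piyaratne and Toda from quasi-properness to projectivity, for every rational $B$-field and under a weaker Bogomolov-Gieseker type hypothesis.
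\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}
Let $X$ be a smooth complex projective variety of dimension $d\ge 1$, and let $\Gamma$ be a torsion free quotient of its numerical Grothendieck group $N(X)$. We write
\[
\Stab_\Gamma(X)
\]
for the space of Bridgeland stability conditions \cite{Bri} on $D^b(X)$ with the support property with respect to $\Gamma$. For $\sigma\in\Stab_\Gamma(X)$ and $v\in\Gamma$, let $\mM_\sigma(v)$ be the stack of $\sigma$-semistable objects of class $v$ and phase in $(0,1]$. Geometric applications of stability conditions depend on the following property of these stacks.

\begin{conj}[{\cite[Conjecture 1.1 (ii)]{PT}}]\label{conj:PT}
The $\sigma$-semistable objects with a given Chern character form an algebraic stack which is quasi-proper and of finite type.
\end{conj}

The main theorem of Piyaratne and Toda \cite[Theorem 1.5]{PT} proves this on one connected component $\Stab^\circ_{\omega,B}(X)$, when $X$ is a 3-fold satisfying the Bogomolov-Gieseker (BG) inequality conjecture of \cite{BMT}. There has been much progress since. Proper good moduli spaces were obtained in \cite{AHH,BLMNPS}. Halpern-Leistner and Robotis \cite{HLR} showed that they exist whenever $\sigma$ has a \emph{mass-Hom bound}, that is, whenever for every $F\in D^b(X)$ there is a constant $C_F$ with
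\[
\dim\Hom(F,E)\le C_F\, m_\sigma(E)\qquad\text{for all } E\in D^b(X).
\]
Here the mass $m_\sigma(E)$ is the sum of $|Z(A)|$ over the Harder-Narasimhan (HN) factors $A$ of $E$. Li \cite{Li} constructed stability conditions on every $X$. On the \emph{distinguished component} containing them, the mass-Hom bound and the properness of moduli spaces were proved in \cite{LLL}, the support property for $N(X)$ in \cite{Che}, and projectivity in \cite{MY}. On the other hand, not every stability condition has a mass-Hom bound \cite{Ctr}.

The boundedness results of \cite{PT} and \cite{LLL} each depend on the way the stability conditions are constructed. We replace the construction by an intrinsic condition on the component. If $-\otimes L$ descends to $\Gamma$ for a line bundle $L$, then it acts on $\Stab_\Gamma(X)$, and we say that a connected component is \emph{preserved by $L$} if it is mapped to itself.

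\begin{thm}\label{thm:main}
Let $X$ be a smooth projective variety, and let $\Sigma\subset\Stab_\Gamma(X)$ be a connected component preserved by some ample line bundle. Then the following hold for every $\sigma\in\Sigma$.
\begin{enumerate}
\item $\sigma$ has a mass-Hom bound, and has the support property with respect to $N(X)$.
\item For every $v\in\Gamma$, the stack $\mM_\sigma(v)$ is a quasi-proper algebraic stack of finite type, open in the stack of complexes. It has a projective good moduli space.
\end{enumerate}
\end{thm}

No BG inequality is assumed, and $\Sigma$ need not contain a point at which skyscraper sheaves are stable. The hypothesis says that $\Sigma$ is invariant under one large volume monodromy. It holds for the distinguished component, since an ample twist translates the parameter $b$ in the continuous family of \cite{Li,LLL}. We show that it holds for $\Stab^\circ_{\omega,B}(X)$. It also holds for every component with a finite orbit under $\operatorname{Pic}(X)$ and, when $K_X$ or $-K_X$ is ample, for every component preserved by the shifted Serre functor $-\otimes\omega_X$.

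\subsection{Mass inequalities}
Fix a very ample line bundle $\oO_X(1)$. For $E\in D^b(X)$ we set
\[
h(E)=\sum_{i\in\mathbb{Z}}\dim H^i(X,E),\qquad \size{E}=\sum_{j=0}^d h(E(j)).
\]
A mass-Hom bound amounts to an inequality $\size{E}\le C\,m_\sigma(E)$. Although this can fail, the following two substitutes always hold.

\begin{thm}\label{thm:ineq}
Let $\sigma\in\Stab_\Gamma(X)$ be arbitrary, and let $Y\in|\oO_X(1)|$. There is $C>0$ such that every $E\in D^b(X)$ satisfies
\begin{gather}
\size{E}\le C\bigl(m_\sigma(E)+\size{E\otimes\oO_Y}\bigr),\label{ineq:A}\\
C^{-1}\size{E}\le\sum_{j=0}^d m_\sigma(E(j))\le C\size{E}.\label{ineq:B}
\end{gather}
\end{thm}

By \eqref{ineq:A}, semistable objects of a given class are always bounded relative to their restrictions to a hyperplane section (Corollary \ref{cor:relative}). From \eqref{ineq:B} we obtain exact criteria for a single stability condition.

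\begin{thm}\label{thm:criterion}
Let $\sigma\in\Stab_\Gamma(X)$, and let $L$ be an ample line bundle.
\begin{enumerate}
\item $\sigma$ has a mass-Hom bound if and only if $m_\sigma(E\otimes L)/m_\sigma(E)$ is bounded above on the set of $\sigma$-semistable objects.
\item All the stacks $\mM_\sigma(v)$ are algebraic of finite type with proper good moduli spaces if and only if, for each $v$, the function $m_\sigma(E\otimes L)$ is bounded on the set of objects $E$ of $\mM_\sigma(v)$.
\end{enumerate}
\end{thm}

The idea behind \eqref{ineq:A} is as follows. The Fourier-Mukai kernels $K$ for which $m_\sigma(\Phi_K(E))$ is controlled by the right hand side of \eqref{ineq:A} form a thick subcategory. It contains every kernel supported on the union of the diagonal and $Y\times X$. On the complement of this union, any extension $\xi$ of degree $d$ between vector bundles pulled back from the second factor splits. We construct such a $\xi$ whose cone has smaller mass than the split extension. Applying the two kernels to $E$ multiplies the difference of these masses by $h(E)$, and this bounds $h(E)$.

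\subsection{Moduli stacks on 3-folds}\label{subsec:intro3}
Let $d=3$. As in \cite{PT}, take $B\in\NS(X)_{\mathbb{Q}}$ and $\omega=\alpha H$, where $H$ is an ample divisor, $\alpha>0$ and $\alpha^2\in\mathbb{Q}$. For $\beta\in\mathbb{Q}$ and $a\in\mathbb{R}$ we put
\begin{gather*}
v_j^\beta=\omega^{3-j}\ch_j^{B+\beta H},\qquad I_\beta=v_2^\beta-\tfrac16v_0^\beta,\qquad \nu_\beta=I_\beta/v_1^\beta,\\
Z^a_\beta=-v_3^\beta+av_1^\beta+iI_\beta .
\end{gather*}
Let $\aA_\beta$ be the double tilt of $\Coh(X)$ defined by the tilt slope $\nu_\beta$ (see Subsection \ref{subsec:tilt}). Let $\Gamma_{\omega,B}$ be the quotient of $N(X)$ by the common kernel of $v_0^\beta,\dots,v_3^\beta$, which does not depend on $\beta$. We need only the following weak form of the BG inequality.

\begin{assum}\label{assum}
There are $a_0\in\mathbb{R}$ and $\delta>0$ such that $v_3^\beta(E)\le a_0v_1^\beta(E)$ for all $\beta\in\mathbb{Q}$ and all $\nu_\beta$-semistable $E$ with $|\nu_\beta(E)|\le\delta$.
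\end{assum}

\begin{thm}\label{thm:3fold}
Suppose that Assumption \ref{assum} holds, and let $a>a_0$. Then the pairs $(Z^a_\beta,\aA_\beta)$, $\beta\in\mathbb{Q}$, lie in one connected component of $\Stab_{\Gamma_{\omega,B}}(X)$. This component is preserved by $\oO_X(H)$, so it satisfies the conclusions of Theorem \ref{thm:main}.

If $X$ satisfies the BG inequality conjecture, then Assumption \ref{assum} holds with $a_0<1/2$ for all $(\omega,B)$. In that case $\mM_\sigma(v)$ has a projective good moduli space for every $\sigma\in\Stab^\circ_{\omega,B}(X)$ and every $v$.
\end{thm}

Here $\Stab^\circ_{\omega,B}(X)$ is by definition the component of $(Z^{1/2}_0,\aA_0)$. Assumption \ref{assum} also holds on some 3-folds where the BG inequality conjecture is false (Remark \ref{rmk:corrected}).

\subsection{Relation to the existing works}
The closest earlier result is the mass-Hom bound on the distinguished component \cite[Theorem 7.5]{LLL}. It is deduced from algebraic stability conditions on $(\mathbb{P}^1)^n$, and applies to projective schemes over any field. For smooth complex varieties it is a special case of Theorem \ref{thm:main}, and our proof is independent of it. In \cite[Section 1.3]{LLL}, the double tilt stability conditions are placed in the distinguished component under the BG inequality conjecture and a further condition on the lattice. Theorem \ref{thm:3fold} has no condition on the lattice. In the other direction, Cheng and Feyzbakhsh \cite{CF} show that Li's stability conditions on 3-folds are double tilts.

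The passage from a mass-Hom bound to proper and projective moduli spaces is not ours. We quote it from \cite{HLR,LLL,Proj} in Theorem \ref{thm:known}. Our contribution is the proof of the bound. Lemma \ref{lem:split} is a relative form of Lichtenbaum's vanishing theorem for non-proper varieties \cite{Kle}. The deformation argument of Section \ref{sec:3fold} is modelled on \cite[Section 8]{BMS}.

Ampleness in Theorem \ref{thm:main} cannot be weakened to strict nefness (Example \ref{exam:Mumford}). We do not determine whether the conditions of Theorem \ref{thm:criterion} hold for every geometric stability condition in $\Stab_{N(X)}(X)$ on a 3-fold. Nor do we classify the components preserved by an ample line bundle.

\subsection{Plan of the paper}
Section \ref{sec:mass} proves Theorem \ref{thm:ineq} for abstract mass functions. Section \ref{sec:moduli} deduces Theorems \ref{thm:main} and \ref{thm:criterion}, and gives a sufficient condition in terms of phases. Section \ref{sec:3fold} proves Theorem \ref{thm:3fold}.

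\subsection{Notations and conventions}
Varieties are irreducible and defined over $\mathbb{C}$. Functors between derived categories, including $\otimes$, are derived. The class of $E$ in $\Gamma$ is $\cl(E)$, and $|\cdot|$ is a fixed norm on $\Gamma_{\mathbb{R}}$. For functions $f,g$ of an object $E$, we write $f\lesssim g$ if $f\le Cg$ with $C$ independent of $E$. Thus the support property of $\sigma=(Z,\pP)$ reads $|\cl(E)|\lesssim|Z(E)|$ for semistable $E$. Cohomology objects with respect to a heart $\aA$ are written $\hH^i_\aA$, and $\langle-\rangle$ is the extension closure. We write $\Coh_0(X)$ for the category of zero dimensional sheaves.

\section{Mass functions on derived categories}\label{sec:mass}

\subsection{Mass functions}
Only three properties of the mass will be used.

\begin{defi}\label{def:mass}
A \emph{mass function} on $D^b(X)$ is a function $m$ from isomorphism classes of objects to $\mathbb{R}_{\ge0}$ such that
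\begin{enumerate}
\item $m(E[1])=m(E)$ and $m(E\oplus F)=m(E)+m(F)$;
\item $m(E_2)\le m(E_1)+m(E_3)$ for every exact triangle $E_1\to E_2\to E_3$;
\item $\inf_{E\ne0}m(E)>0$.
\end{enumerate}
\end{defi}

For morphisms $f\colon E\to F$ and $g\colon F\to F'$, these conditions and the octahedral axiom give
\begin{equation}\label{eq:cone}
\begin{aligned}
|m(E)-m(F)|&\le m(\Cone f),\\
m(\Cone(g\circ f))&\le m(\Cone f)+m(\Cone g).
\end{aligned}
\end{equation}

\begin{lem}\label{lem:compare}
For $\sigma\in\Stab_\Gamma(X)$, the function $m_\sigma$ is a mass function. If $\sigma$ and $\tau$ lie in the same connected component, then $m_\sigma\lesssim m_\tau\lesssim m_\sigma$.
\end{lem}

\begin{proof}
Condition (i) is clear, (ii) is \cite[Proposition 3.3]{Ike}, and (iii) follows from the support property. The second claim is well known. Suppose that the slicings of $\sigma$ and $\tau$ are at distance less than $1/4$. Then every $\sigma$-semistable $E$ satisfies
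\[
m_\tau(E)\le\sqrt2\,|Z_\tau(E)|\lesssim|\cl(E)|\lesssim m_\sigma(E).
\]
By (ii) we get $m_\tau\lesssim m_\sigma$ on all objects, and the reverse inequality holds by symmetry. So the classes of the equivalence relation in question are open.
\end{proof}

In the rest of this section $m$ is any mass function on $D^b(X)$. We prove Theorem \ref{thm:ineq} with $m$ in place of $m_\sigma$.

\subsection{Kernels with controlled mass}
Let $p,q\colon X\times X\to X$ be the projections, and let $\Delta$ be the diagonal. For $K\in D^b(X\times X)$ put $\Phi_K(E)=q_*(p^*E\otimes K)$. Since $\Phi_{A\boxtimes F}(E)=\dR\Gamma(E\otimes A)\otimes_{\mathbb{C}}F$, we have
\begin{equation}\label{eq:box}
m(\Phi_{A\boxtimes F}(E))=h(E\otimes A)\,m(F).
\end{equation}
For a non-negative function $u$ on the objects of $D^b(X)$, we define
\[
\kK(u)=\{K\in D^b(X\times X): m(\Phi_K(E))\lesssim u(E)\},
\]
where the implied constant may depend on $K$. By Definition \ref{def:mass}, this is a thick subcategory.

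The bundle $G=\bigoplus_{j=0}^d\oO_X(j)$ generates $D^b(X)$ as a thick subcategory \cite[Theorem 4]{Orl}. Hence $G\boxtimes G$ generates $D^b(X\times X)$ \cite[Theorem 2.1.2, Lemma 3.4.1]{BvdB}.

\begin{lem}\label{lem:easy}
For fixed $F\in D^b(X)$ and $K\in D^b(X\times X)$, we have
\[
\size{E\otimes F}\lesssim\size{E},\qquad m(\Phi_K(E))\lesssim\size{E}.
\]
\end{lem}

\begin{proof}
The objects $F$ with $h(E\otimes F)\lesssim\size{E}$ form a thick subcategory containing $G$, which is therefore $D^b(X)$. This gives the first inequality. For the second, $\kK(\size{\cdot})$ contains $G\boxtimes G$ by \eqref{eq:box}.
\end{proof}

Now fix $Y\in|\oO_X(1)|$ and set
\[
u(E)=m(E)+\size{E\otimes\oO_Y},\qquad S=\Delta\cup(Y\times X),\qquad\Omega=(X\times X)\setminus S.
\]

\begin{lem}\label{lem:supported}
Every object of $D^b(X\times X)$ supported on $S$ belongs to $\kK(u)$.
\end{lem}

\begin{proof}
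By \eqref{eq:box} we have $(G\boxtimes G)\otimes\oO_{Y\times X}\in\kK(u)$. Therefore $K\otimes\oO_{Y\times X}\in\kK(u)$ for every $K$. Filtering $\oO_{nY}$, we get $K\otimes\oO_{nY\times X}\in\kK(u)$ for every $K$ and $n\ge1$. If $K$ is supported on $Y\times X$, then the natural map $K\otimes p^*\oO_X(-nY)\to K$ vanishes for large $n$. So $K$ is a direct summand of $K\otimes\oO_{nY\times X}$, and it lies in $\kK(u)$.

Next, $\oO_\Delta\in\kK(u)$ because $m\le u$. The cone of $\Delta_*\oO_X(j)\to\Delta_*\oO_X(j+1)$ is supported on $Y\times X$. Hence $\Delta_*G\in\kK(u)$, and so $\Delta_*F\in\kK(u)$ for all $F\in D^b(X)$. Filtering by powers of the ideal of $\Delta$, we see that $\kK(u)$ contains every coherent sheaf supported on $\Delta$.

Finally, a coherent sheaf supported on $S$ is an extension of a sheaf supported on $\Delta$ by a sheaf supported on $Y\times X$. The lemma follows by taking cohomology sheaves.
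\end{proof}

\begin{cor}\label{cor:open}
If $K_1|_\Omega\cong K_2|_\Omega$, then
$|m(\Phi_{K_1}(E))-m(\Phi_{K_2}(E))|\lesssim u(E)$.
\end{cor}

\begin{proof}
The category $D^b(\Omega)$ is the Verdier quotient of $D^b(X\times X)$ by the objects supported on $S$. So there are morphisms $K_1\leftarrow K\to K_2$ whose cones are supported on $S$. Apply \eqref{eq:cone} and Lemma \ref{lem:supported}.
\end{proof}

\subsection{Extensions of top degree}
We now produce two kernels which agree on $\Omega$ but have different masses.

\begin{lem}\label{lem:split}
Let $F,F'$ be vector bundles on $X$. For every morphism $\xi\colon F\to F'[d]$, the restriction of $q^*\xi$ to $\Omega$ is zero.
\end{lem}

\begin{proof}
Put $V=F^\vee\otimes F'$ and $W=V^\vee\otimes\omega_X$. The open set $U=X\setminus Y$ is affine, with coordinate ring $R$, and $\Omega=(U\times X)\setminus\Delta$. Let $\mathcal I$ be the ideal of the diagonal in $U\times X$. It suffices to find $k$ such that every morphism $\oO\to q^*V[d]$ on $U\times X$ factors through $\oO/\mathcal I^k$.

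The module of jets $J_k=H^0(U\times X,\ q^*W\otimes\oO/\mathcal I^k)$ is a finite projective $R$-module, with fibre $W/\mathfrak m_x^kW$ at $x\in U$. Relative duality for $U\times X\to U$ identifies the map
\begin{equation}\label{eq:dual}
\Hom(\oO/\mathcal I^k,q^*V[d])\longrightarrow\Hom(\oO,q^*V[d])
\end{equation}
with the $R$-dual of the Taylor expansion $H^0(X,W)\otimes R\to J_k$. The sets
\[
\{([s],x):s\in\mathfrak m_x^kW\}\subset\mathbb{P}(H^0(X,W))\times X
\]
are closed, decrease with $k$, and have empty intersection. So they are empty for large $k$. For such $k$ the Taylor expansion is injective on every fibre, and \eqref{eq:dual} is surjective.
\end{proof}

\begin{lem}\label{lem:visible}
There are vector bundles $F,F'$ on $X$ and a morphism $\xi\colon F\to F'[d]$ with $m(\Cone\xi)<m(F)$.
\end{lem}

\begin{proof}
Choose finite surjective morphisms
\[
X\xrightarrow{\ \pi\ }\mathbb{P}^d\xleftarrow{\ \rho\ }(\mathbb{P}^1)^d .
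\]
Both are flat. The exact functor $\pi^*\rho_*$ sends vector bundles to vector bundles and non-zero objects to non-zero objects. Thus $m\circ\pi^*\rho_*$ is a mass function, and we may assume that $X=(\mathbb{P}^1)^d$.

Say that an object of $D^b(\mathbb{P}^1)$ has \emph{weight at most $w$} if it is an iterated extension of at most $w$ shifts of $\oO$ and $\oO(1)$. A skyscraper sheaf has weight at most $2$. So for $l\ge1$ the line bundles $\oO(\pm l)$ have weight at most $2l+1$. Let $c_1$ be the largest mass of the line bundles $\oO(e_1,\dots,e_d)$ with $e_i\in\{0,1\}$. If $E_i$ has weight at most $w_i$, then
\[
m(E_1\boxtimes\dots\boxtimes E_d)\le c_1w_1\cdots w_d .
\]
Let $f$ be a morphism on $\mathbb{P}^1$ between objects of weight at most $2l+1$, whose cone has weight at most $2$. We write $f^{\boxtimes d}$ as a composition of $d$ morphisms, each applying $f$ in one factor and the identity in the others. Then \eqref{eq:cone} gives
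\begin{equation}\label{eq:weight}
m(\Cone f^{\boxtimes d})\le\epsilon_l,\qquad\text{where }\epsilon_l=2dc_1(2l+1)^{d-1}.
\end{equation}

We apply this twice. First let $f$ be the restriction $\oO(l)\to\oO_T$ to a set $T$ of $l$ distinct points. Its cone is $\oO[1]$. The target of $f^{\boxtimes d}$ is a direct sum of $l^d$ skyscraper sheaves. With $F=\oO(l,\dots,l)$ and $c_0=\inf_{E\ne0}m(E)$, we obtain
\[
m(F)\ge c_0l^d-\epsilon_l .
\]
Next let $f\colon\oO(l)\to\oO(-l)[1]$ be the class of an exact sequence
\[
0\to\oO(-l)\to\oO^{\oplus2}\to\oO(l)\to0 .
\]
Its cone is $\oO^{\oplus2}[1]$. Then $\xi=f^{\boxtimes d}$ is a morphism $F\to F^\vee[d]$ with $m(\Cone\xi)\le\epsilon_l$. Since $2\epsilon_l<c_0l^d$ for large $l$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ineq}}
\begin{proof}
Take $\xi\colon F\to F'[d]$ as in Lemma \ref{lem:visible}. By Lemma \ref{lem:split}, the kernels $q^*\Cone\xi$ and $q^*(F[1]\oplus F'[d])$ are isomorphic on $\Omega$. Corollary \ref{cor:open} and \eqref{eq:box} give
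\[
h(E)\,\bigl(m(F)+m(F')-m(\Cone\xi)\bigr)\lesssim u(E).
\]
The second factor on the left is a positive constant, so $h(E)\lesssim u(E)$. Moreover $h(E(j))\le h(E)+\size{E\otimes\oO_Y}$ for $0\le j\le d$. This proves \eqref{ineq:A}.

Choose $Y_0,\dots,Y_d\in|\oO_X(1)|$ with empty intersection. Put $E_0=E(d)$ and $E_{i+1}=E_i\otimes\oO_{Y_i}$, so that $E_{d+1}=0$. By \eqref{ineq:A} we have $\size{E_i}\lesssim m(E_i)+\size{E_{i+1}}$. For $i\le d$, the Koszul complex gives
\[
m(E_i)\le\sum_{j=0}^i\binom ij m(E(d-j)).
\]
Using Lemma \ref{lem:easy} for the first step, we get
\[
\size{E}\lesssim\size{E_0}\lesssim\sum_{i=0}^dm(E_i)\lesssim\sum_{j=0}^dm(E(j)).
\]
The other half of \eqref{ineq:B} is Lemma \ref{lem:easy} for $K=\Delta_*G$.
\end{proof}

\section{Moduli stacks of semistable objects}\label{sec:moduli}

\subsection{Hom bounds and moduli spaces}
Let $\sigma=(Z,\pP)\in\Stab_\Gamma(X)$. By Serre duality,
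\[
H^i(E\otimes G)=\Hom(G^\vee,E[i])=\Hom(E[i],G^\vee\otimes\omega_X[d])^\vee .
\]
Comparing phases, we find $n$ such that
\begin{equation}\label{eq:range}
H^i(E\otimes G)=0\qquad\text{for all }E\in\pP((0,1])\text{ and }|i|>n .
\end{equation}
So a mass-Hom bound implies $\size{E}\lesssim m_\sigma(E)$ for semistable $E$, and then for all $E$ by the HN filtration. The converse follows from Lemma \ref{lem:easy}.

We use the following known results.

\begin{thm}\label{thm:known}
Let $\sigma\in\Stab_\Gamma(X)$.
\begin{enumerate}
\item \emph{(\cite[Theorem 2.35]{HLR})} Suppose that $\size{E}\le f(m_\sigma(E))$ for some non-decreasing function $f$ and all $E$. Then each $\mM_\sigma(v)$ is an open substack of finite type of the stack of complexes, and it has a proper good moduli space.
\item \emph{(\cite[Section 8]{LLL})} If $\sigma$ has a mass-Hom bound, then it is a stability condition over $\mathbb{C}$ in the sense of \cite{BLMNPS}. In particular each $\mM_\sigma(v)$ is quasi-proper.
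\item \emph{(\cite{Proj})} If $\Gamma=N(X)$ and $\sigma$ has a mass-Hom bound, then the good moduli space of each $\mM_\sigma(v)$ is projective.
\end{enumerate}
\end{thm}

Recall that a set of objects is \emph{bounded} if its members all occur in one family over a scheme of finite type. The following statement needs no hypothesis on $\sigma$.

\begin{cor}\label{cor:relative}
Let $\mathcal S$ be a set of objects of $\mM_\sigma(v)$, and let $Y\in|\oO_X(1)|$. If $\{E\otimes\oO_Y:E\in\mathcal S\}$ is bounded, then so is $\mathcal S$.
\end{cor}

\begin{proof}
By \eqref{ineq:A}, the function $\size{E}$ is bounded on $\mathcal S$. Together with \eqref{eq:range}, this bounds both the dimensions and the degrees of $\Hom^*(G^\vee,E)$. Since $G^\vee$ is a generator, the objects satisfying such bounds form a quasi-compact stack \cite[Proposition 3.20]{TV}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:criterion} and \ref{thm:main}}
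We may take $\oO_X(1)=L^{r}$ for some $r>0$.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
(i) Suppose that $m_\sigma(E\otimes L)\lesssim m_\sigma(E)$ for semistable $E$. By subadditivity this holds for all $E$. Iterating, we get $m_\sigma(E(j))\lesssim m_\sigma(E)$ for $0\le j\le d$, and \eqref{ineq:B} gives $\size{E}\lesssim m_\sigma(E)$. The converse holds because $m_\sigma(E\otimes L)\lesssim\size{E}$ by Lemma \ref{lem:easy}.

(ii) If $\mM_\sigma(v)$ is of finite type, then $\size{E}$ is bounded on it, and hence so is $m_\sigma(E\otimes L)$. Conversely, suppose that $m_\sigma(E\otimes L)$ is bounded on each $\mM_\sigma(v)$, and fix $t>0$. By the support property, the objects of mass at most $t$ have a bounded number of HN factors, and the classes of these factors lie in a finite subset of $\Gamma$. So
\[
g(t)=\sup\{m_\sigma(E\otimes L):m_\sigma(E)\le t\}
\]
is finite, and $g$ is non-decreasing. Then $m_\sigma(E(j))\le g^{\circ rj}(m_\sigma(E))$. By \eqref{ineq:B}, the hypothesis of Theorem \ref{thm:known} (i) holds.
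\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\Sigma$ is preserved by the ample line bundle $L$, and let $\sigma\in\Sigma$. Then $\tau=\sigma\otimes L^{-1}$ lies in $\Sigma$, and $m_\tau(E)=m_\sigma(E\otimes L)$. By Lemma \ref{lem:compare} and Theorem \ref{thm:criterion} (i), $\sigma$ has a mass-Hom bound.

As observed in \cite[Theorem 2.1]{Che}, this gives $|\chi(F,E)|\lesssim m_\sigma(E)$ for each $F$, which is the support property for $N(X)$. In particular, only finitely many classes of $N(X)$ over a given $v\in\Gamma$ contain semistable objects. So $\mM_\sigma(v)$ is a finite disjoint union of stacks to which all parts of Theorem \ref{thm:known} apply.
\end{proof}

\subsection{A criterion in terms of phases}
The conclusions of Theorem \ref{thm:main} can also be obtained from the slicing of $\sigma$, without exhibiting a path. The two inclusions in \eqref{eq:Li} below are non-strict forms of the Bayer property and the restriction property of \cite{Li}.

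Let $L=\oO_X(H)$ be ample, and let $\Gamma_H$ be the quotient of $N(X)$ by the common kernel of the maps $H^{d-j}\ch_j$, $0\le j\le d$. Let $x\in X$ be a point, and let $C\subset X$ be a curve cut out by $d-1$ divisors which are multiples of $H$.

\begin{prop}\label{prop:Li}
Let $\sigma=(Z,\pP)\in\Stab_{\Gamma_H}(X)$ be such that $Z(\oO_x)$ and $Z(\oO_C)$ are linearly independent over $\mathbb{R}$. Suppose that for some integer $k>d/2$ and all $\phi$ we have
\begin{equation}\label{eq:Li}
\pP(\phi)\otimes L\subset\pP(\ge\phi),\qquad\pP(\phi)\otimes L^{k}\subset\pP(\le\phi+1).
\end{equation}
Then the conclusions of Theorem \ref{thm:main} hold on the connected component of $\sigma$.
\end{prop}

\begin{proof}
We claim that there is $\eta>0$ such that $\pP(\phi)\otimes L\subset\pP([\phi,\phi+1-\eta])$ for all $\phi$. Granting this, for semistable $E$ we have
\[
m_\sigma(E\otimes L)\lesssim|Z(E\otimes L)|\lesssim|\cl(E)|\lesssim m_\sigma(E).
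\]
Theorem \ref{thm:criterion} (i) and Lemma \ref{lem:compare} then give the mass-Hom bound on the component, and we finish as in the proof of Theorem \ref{thm:main}.

By \eqref{eq:Li} and orthogonality, for $0\le j\le k$ we have
\[
\pP(\phi)\otimes L^{j}\subset\pP([\phi,\phi+1]),\qquad\pP(\phi)\otimes L^{-j}\subset\pP([\phi-1,\phi]).
\]
Suppose that the claim fails. For each small $\eta>0$ there are then $\phi\in(0,1]$, an object $E\in\pP(\phi)$ and a triangle $A\to E\otimes L\to A'$ with
\[
0\ne A\in\pP(\ge\phi+1-\eta),\qquad A'\in\pP(<\phi+1-\eta).
\]
The object $F=A\otimes L^{-1}$ is an extension of $E$ by $A'\otimes L^{-1}[-1]$, so it lies in $\pP(\le\phi)$. Together with $F\otimes L=A$, this gives
\[
F\otimes L^j\in
\begin{cases}
\pP([\phi-\eta,\phi]) & \text{for }1-k\le j\le0,\\
\pP([\phi+1-\eta,\phi+1]) & \text{for }1\le j\le k.
\end{cases}
\]
Let $\eta\to0$, and pass to a sequence along which $\phi$ tends to $\psi$ and $\cl(F)/|\cl(F)|$ tends to $w$. The support property gives $Z(w)\ne0$. The polynomial $P(j)=e^{-i\pi\psi}Z(w\otimes L^j)$ has degree at most $d$ and is real at $2k>d$ integers, so it has real coefficients. It is not constant, since $P(0)>0\ge P(1)$.

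The operator $T=1-(-\otimes L^{-1})$ on $(\Gamma_H)_{\mathbb{R}}$ is nilpotent with one Jordan block, and $\ker T^2$ is spanned by $\cl(\oO_x)$ and $\cl(\oO_C)$. Let $e$ be maximal with $T^ew\ne0$. Then $e\ge1$ as $P$ is not constant, and $T^{e-1}w$, $T^ew$ form a basis of $\ker T^2$. Since $P$ is real, $Z$ maps both vectors into $e^{i\pi\psi}\mathbb{R}$. This contradicts the hypothesis on $Z$.
\end{proof}

\subsection{The role of ampleness}
A stability condition without a mass-Hom bound on a ruled surface was given in \cite{Ctr}. The following example is of that kind. We include it only to point out its invariance under a strictly nef line bundle.

\begin{exam}\label{exam:Mumford}
Let $X$ be Mumford's ruled surface \cite[Example I.10.6]{Har}. It carries a divisor $D$ with $D^2=0$ which is positive on every curve. Let $\aA$ be the tilt of $\Coh(X)$ at zero for the slope $D\ch_1/\ch_0$, and put
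\[
Z=-\ch_2+\ch_0+iD\ch_1 .
\]
If $F$ is torsion free and semistable of slope zero, then $\ch_1(F)$ is proportional to $D$. The Bogomolov inequality for nef classes \cite{GKP} gives $\ch_2(F)\le0$, so $Z(F[1])<0$. Also a torsion sheaf with $D\ch_1=0$ is zero dimensional. Hence $Z$ is a stability function on $\aA$. It has discrete image, and the HN property follows as in \cite[Proposition 7.1]{BriK3}. Thus $\sigma=(Z,\aA)$ lies in $\Stab_\Gamma(X)$ for $\Gamma=N(X)/\ker Z$.

Tensoring with $\oO_X(D)$ preserves $\aA$, and $Z(E(D))=Z(E)-\Imm Z(E)$. So it preserves the $\widetilde{\mathrm{GL}}{}^+_2(\mathbb{R})$-orbit of $\sigma$, and hence the component of $\sigma$. However, the objects
\[
\oO_X(nD)[1]\oplus\oO_X(-nD)[1],\qquad n\ge0,
\]
are semistable of phase $1$, have the same Chern character, and form an unbounded set.
\end{exam}

\section{Double tilting on 3-folds}\label{sec:3fold}

We keep the notation of Subsection \ref{subsec:intro3}. When only one value of $\beta$ is involved, we drop it from the notation.

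\subsection{Tilt stability}\label{subsec:tilt}
Let $\bB$ be the heart generated by the sheaves whose HN slopes for $\mu=v_1/v_0$ are positive, and by the shifts $F[1]$ of the sheaves whose HN slopes are non-positive. On $\bB$ we have $v_1\ge0$, and we set $\nu=\infty$ when $v_1=0$. The category $\bB$ is noetherian, and $\nu$ has the HN property \cite{BMT,PT}. Let $\tT\subset\bB$ (resp.\ $\fF\subset\bB$) consist of the objects whose HN slopes for $\nu$ are positive (resp.\ non-positive). The double tilt is
\[
\aA=\langle\fF[1],\tT\rangle .
\]
If $E\in\bB$ has $v_1(E)=0$, then $I(E)\ge0$, with equality only for $E\in\Coh_0(X)$. Every $\mu$-semistable sheaf and every $\nu$-semistable object satisfies
\begin{equation}\label{eq:Bog}
v_1^2-2v_0v_2\ge0
\end{equation}
by \cite[Corollary 7.3.2]{BMT} and the classical BG inequality. Substituting $v_2=I+v_0/6$, we get $v_0^2\le3v_1^2+6|v_0||I|$. Hence $\nu$-semistable objects satisfy
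\begin{equation}\label{eq:rank}
|v_0|\le2v_1+6|I| .
\end{equation}
The next lemma is a case of \cite[Proposition 3.13]{PT} and its proof.

\begin{lem}\label{lem:slopes}
For $E\in\aA$, the HN slopes of $\hH^0(E)$ for $\mu$ are greater than $1/\sqrt3$, and those of $\hH^{-2}(E)$ are at most $-1/\sqrt3$.
\end{lem}

\begin{proof}
The last HN factor $Q$ of $\hH^0(E)$ is a quotient of $\hH^0_\bB(E)$ in $\bB$, so it lies in $\tT$. If $v_0(Q)>0$, then $v_2(Q)>v_0(Q)/6$, and \eqref{eq:Bog} gives $\mu(Q)^2>1/3$. For the first HN factor $P$ of $\hH^{-2}(E)$ we have $P[1]\in\fF$. So $v_2(P)\ge v_0(P)/6$, and $\mu(P)^2\ge1/3$. Finally, $\mu(P)\le0<\mu(Q)$.
\end{proof}

\subsection{The weak BG inequality}

\begin{lem}\label{lem:BG}
If $X$ satisfies the BG inequality conjecture, then Assumption \ref{assum} holds with $\delta=1/4$ and $a_0=5/36$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.4]{PT}, the conjecture implies that every $\nu$-semistable object satisfies
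\[
v_1^2-2v_0v_2+12v_2^2-18v_1v_3\ge0 .
\]
For finite $\nu$, this reads $v_3\le\frac1{18}v_1+\frac23\nu v_2$, while \eqref{eq:Bog} reads $12v_2^2\le v_1^2+12\nu v_1v_2$. If $|\nu|\le1/4$, the latter gives $|v_2|\le v_1/2$. Hence $v_3\le(\frac1{18}+\frac1{12})v_1$.
\end{proof}

\begin{rmk}\label{rmk:corrected}
Assumption \ref{assum} also follows from the BG inequality conjecture with a correction term $\gamma\cdot\ch_1^{B+\beta H}$, where $\gamma$ is a fixed curve class. Indeed, it suffices to treat $\nu$-stable objects. By \cite[Lemma 3.14]{PT}, an object which is $\nu_\beta$-stable of slope $\vartheta$ is tilt stable of slope zero for $(\sqrt{3\vartheta^2+1}\,\omega,\ B+\beta H+\vartheta\omega)$. For $|\vartheta|\le1$, the corrected inequality at that point bounds $v_3$ above by a constant multiple of
\[
|v_0|+v_1+|v_2|+|\gamma\cdot\ch_1^{B+\beta H}| .
\]
This is at most a constant multiple of $v_1$, by \eqref{eq:rank}, \cite[Theorem 3.5]{BMS} and the Hodge index theorem. By \cite{BMSZ}, Theorem \ref{thm:3fold} thus applies to every Fano 3-fold with $H=-K_X$ and $B=0$. This includes the counterexample of \cite{Sch} to the uncorrected conjecture.
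\end{rmk}

\subsection{Uniform support property}
From now on we suppose that Assumption \ref{assum} holds, fix $a>a_0$, and write $\sigma_\beta=(Z,\aA)=(Z^a_\beta,\aA_\beta)$. Thus
\begin{equation}\label{eq:weak}
\Ree Z(E)\ge(a-a_0)v_1(E)>0
\end{equation}
for every $\nu$-semistable $E$ with $|\nu(E)|\le\delta$. The following lemma goes back to \cite[Section 5]{BMT}.

\begin{lem}\label{lem:HN}
$Z$ is a stability function on $\aA$ with the HN property.
\end{lem}

\begin{proof}
An object of $\aA$ with $I=0$ is an extension of a zero dimensional sheaf by $F[1]$, where $F$ is zero or $\nu$-semistable of slope zero. So $Z$ is a stability function by \eqref{eq:weak}. As $I$ has discrete image, it suffices to show that $\aA$ is noetherian. Since $\bB$ is noetherian, the argument of \cite[Lemma 2.17]{PT} reduces this to the following statement: for fixed $U\in\fF$, the length of $Q$ is bounded over all exact sequences $0\to U\to U'\to Q\to0$ in $\bB$ with $U'\in\fF$ and $Q\in\Coh_0(X)$.

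Let $U^\vee$ be the derived dual. Since $\Hom(\oO_x,U[i])=0$ for all $x$ and $i\le0$, we have $\hH^j(U^\vee)=0$ for $j\ge3$. A pure one dimensional quotient $T$ of $\hH^2(U^\vee)$ would give a non-zero map $T^\vee[2]\to U$ from a one dimensional sheaf, which is impossible as such sheaves lie in $\tT$. So $\hH^2(U^\vee)$ has finite length. The class $Q\to U[1]$ of the sequence dualizes to a map $\hH^2(U^\vee)\to Q^\vee[3]$. This map is surjective, since $\Hom(\oO_x,U')=0$ for all $x$. Hence the length of $Q$ is bounded.
\end{proof}

\begin{lem}\label{lem:support}
Let $E\in\aA$ be $\sigma_\beta$-semistable of phase $\phi$.
\begin{enumerate}
\item If $\phi\le1/2$, the HN slopes of $\hH^{-1}_\bB(E)$ for $\nu$ are less than $-\delta$. If $\phi\ge1/2$, those of $\hH^0_\bB(E)$ are greater than $\delta$.
\item We have $\max_j|v_j(E)|\le C|Z(E)|$, where $C$ depends only on $a$, $a_0$ and $\delta$.
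\end{enumerate}
\end{lem}

\begin{proof}
A subobject $P\subset E$ in $\aA$ has phase at most $\phi$ and $I(P)\le I(E)$. If $\phi=1$, then also $|Z(P)|\le|Z(E)|$. In all cases it follows that
\[
-\Ree Z(P)\le\max(0,-\Ree Z(E)),\qquad\Ree Z(E/P)\le\max(0,\Ree Z(E)).
\]
Let $F_0\subset\hH^{-1}_\bB(E)$ be the part of the HN filtration with slopes in $[-\delta,0]$. Let $T_0$ be the HN quotient of $\hH^0_\bB(E)$ with slopes in $(0,\delta]$. In $\aA$, the object $F_0[1]$ is a subobject of $E$ and $T_0$ is a quotient of $E$. So \eqref{eq:weak} gives
\begin{align*}
(a-a_0)v_1(F_0)&\le\max(0,-\Ree Z(E)),\\
(a-a_0)v_1(T_0)&\le\max(0,\Ree Z(E)).
\end{align*}
This proves (i).

Now let $A$ run over the HN factors for $\nu$ of $\hH^{-1}_\bB(E)$ and of $\hH^0_\bB(E)$. Then $\sum_A|I(A)|=I(E)$. The factors not belonging to $F_0$ or $T_0$ satisfy $v_1(A)\le|I(A)|/\delta$. Hence
\[
\sum_Av_1(A)\le\Bigl(\frac1{a-a_0}+\frac1\delta\Bigr)|Z(E)| .
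\]
With \eqref{eq:rank}, this bounds $v_0(E)$, $v_1(E)$ and $v_2(E)$ as required. Finally, $v_3=av_1-\Ree Z$.
\end{proof}

In particular $\sigma_\beta\in\Stab_{\Gamma_{\omega,B}}(X)$.

\subsection{Variation of the $B$-field}
We compare $\beta$ with a nearby rational number $\beta'=\beta+\alpha\vartheta$, and mark the data at $\beta'$ by a prime. Then
\begin{equation}\label{eq:twist}
v_j'=\sum_{i=0}^j\frac{(-\vartheta)^i}{i!}\,v_{j-i}.
\end{equation}
Let $\pP$ be the slicing of $\sigma_\beta$.

\begin{lem}\label{lem:hearts}
There is $\vartheta_0>0$, depending only on $\delta$, such that $\aA'\subset\pP((-1/2,3/2))$ whenever $|\vartheta|\le\vartheta_0$.
\end{lem}

\begin{proof}
We have $\mu=\mu'+\vartheta$. So for $|\vartheta|<1/\sqrt3$, Lemma \ref{lem:slopes} gives $\aA'\subset\langle\bB[1],\bB\rangle$. Hence $\aA'$ is the tilt of $\bB$ at the torsion pair $(\aA'\cap\bB,\ \aA'[-1]\cap\bB)$ \cite[Lemma 1.1.2]{Pol}.

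Let $A\in\bB$ be $\nu$-semistable with $|\nu(A)|>\delta$, where $\nu(A)=\infty$ is allowed. Then $v_1(A)\le|I(A)|/\delta$. By \eqref{eq:twist} and \eqref{eq:rank}, for small $\vartheta_0$ we have
\[
|I'(A)-I(A)|\le\Bigl(\frac{|\vartheta|+\vartheta^2}{\delta}+3\vartheta^2\Bigr)|I(A)|\le\tfrac12|I(A)| .
\]
If $\nu(A)<-\delta$, then $I'(A)<0$, so $A\notin\aA'$. If $\nu(A)>\delta$, then either $I'(A)>0$ or $A\in\Coh_0(X)$, so $A\notin\aA'[-1]$. A torsion class is closed under quotients, and a torsion free class is closed under subobjects. It follows that for $E'\in\aA'$, the HN slopes for $\nu$ of $\hH^0_\bB(E')$ are at least $-\delta$, and those of $\hH^{-1}_\bB(E')$ are at most $\delta$.

Let $E\in\pP(\phi)$ with $0<\phi\le1$. By Lemma \ref{lem:support} (i),
\begin{align*}
\Hom(E',E[-1])&=\Hom(\hH^0_\bB(E'),\hH^{-1}_\bB(E))=0&&\text{if }\phi\le1/2,\\
\Hom(E[1],E')&=\Hom(\hH^0_\bB(E),\hH^{-1}_\bB(E'))=0&&\text{if }\phi\ge1/2.
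\end{align*}
For $n\ge2$ we have $\Hom(E',E[-n])=\Hom(E[n],E')=0$, since both hearts lie in $\langle\bB[1],\bB\rangle$. These vanishings prove the lemma.
\end{proof}

The following uniqueness statement is standard (compare \cite[Lemma 8.11]{BMS} and \cite{FLZ}).

\begin{lem}\label{lem:unique}
Let $\aA_1,\aA_2$ be hearts of bounded t-structures with a common stability function. If $\aA_1\subset\langle\aA_2[1],\aA_2,\aA_2[-1]\rangle$, then $\aA_1=\aA_2$.
\end{lem}

\begin{proof}
Write $(\dD_i^{\le0},\dD_i^{\ge0})$ for the two t-structures. Taking orthogonals in the hypothesis, we get $\dD_2^{\le0}\subset\dD_1^{\le1}$ and $\dD_2^{\ge0}\subset\dD_1^{\ge-1}$. Let $E\in\aA_1$ and $A=\hH^{-1}_{\aA_2}(E)[1]$. Then $A\in\dD_1^{\le0}$. The triangle $(\tau_2^{\ge0}E)[-1]\to A\to E$ shows that $A\in\dD_1^{\ge0}$. So $A\in\aA_1\cap\aA_2[1]$, and the common stability function forces $A=0$. The dual argument gives $\hH^1_{\aA_2}(E)=0$. Thus $\aA_1\subset\aA_2$, and the two hearts coincide.
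\end{proof}

\subsection{Proof of Theorem \ref{thm:3fold}}
\begin{proof}
By Lemma \ref{lem:support} (ii) and \eqref{eq:twist}, there is $\vartheta_1\in(0,\vartheta_0]$, independent of $\beta$, such that
\[
|Z'(E)-Z(E)|<\sin(\pi/10)\,|Z(E)|
\]
for all $\sigma_\beta$-semistable $E$ whenever $|\vartheta|\le\vartheta_1$. We apply Bridgeland's deformation theorem \cite[Theorem 7.1]{Bri}, in which any $\varepsilon_0<1/8$ is allowed because of the support property. It lifts the segment from $Z$ to $Z'$ to a path in $\Stab_{\Gamma_{\omega,B}}(X)$ starting at $\sigma_\beta$. The end point is $(Z',\mathcal Q)$, where the slicing $\mathcal Q$ is at distance less than $1/10$ from $\pP$. By Lemma \ref{lem:hearts} we have $\aA'\subset\mathcal Q((-1,2])$. Lemma \ref{lem:unique} then shows that the end point is $\sigma_{\beta'}$.

Since $\vartheta_1$ does not depend on $\beta$, all the $\sigma_\beta$ lie in one connected component. Tensoring with $\oO_X(H)$ descends to $\Gamma_{\omega,B}$ and sends $\sigma_\beta$ to $\sigma_{\beta+1}$. So this component is preserved by $\oO_X(H)$, and Theorem \ref{thm:main} applies. The last assertions follow from Lemma \ref{lem:BG} by taking $a=1/2$.
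\end{proof}

\end{document}
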